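\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\sumprime}{\sideset{}{'}\sum}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
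\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\title{On the density of integers of the form $Ax^2+By^4+Cz^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a positive proportion of the natural numbers are the sum of a square and two fourth powers. The same holds for $Ax^2+By^4+Cz^4$, for any positive integers $A,B,C$, in every arithmetic progression where there is no congruence obstruction. The best previous lower bound for the number of such integers up to $N$ was of order $N/(\log\log N)^{5/2}$. The main step is a bound of the correct order for the number of solutions of $y_1^4+y_2^4\equiv y_3^4+y_4^4 \pmod d$, on average over $d$ of size $P^2$, when the $y_i$ lie in a suitable dense subset of $[1,P]$.
\end{abstract}

\maketitle

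\section{Introduction}
\label{sec:intro}

Let $A,B,C$ be positive integers. Call an integer $n$ \textit{represented} if the equation
\begin{equation}\label{eq:main}
    Ax^2+By^4+Cz^4=n
\end{equation}
has a solution in positive integers. Since $\frac12+\frac14+\frac14=1$, the number of triples for which the left side is at most $N$ has order $N$. There are thus just enough triples to represent a positive proportion of the integers. Whether they do so has been an open problem, even for $A=B=C=1$.

We show that they do, and that the only thing which can prevent this within an arithmetic progression is a congruence obstruction.

\begin{theorem}\label{thm:density}
    Fix positive integers $A,B,C,s$ and an integer $n_0$ such that $Ax^2+By^4+Cz^4\equiv n_0 \pmod s$ is soluble. There is a constant $c_0>0$ such that, for all sufficiently large $N$,
    \[\#\{n\le N : n\equiv n_0 \ (\mathrm{mod}\ s),\ n \text{ is represented}\}\ge c_0N.\]
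\end{theorem}

\begin{example}[see \S\ref{sec:examples}]\label{ex:111}
    Take $A=B=C=1$. The sums of a square and two fourth powers have positive lower density, and upper density less than $0.365$. An arithmetic progression contains a positive proportion of such sums if and only if it contains a positive integer which is not of the form
    \begin{equation}\label{eq:excluded}
        16^km, \qquad k\ge0,\quad m\equiv 7,8,12,13,14,15 \pmod{16}.
    \end{equation}
\end{example}

\begin{remark}
    The proof is unconditional and $c_0$ is effective, though very small. We do not prove that the represented integers have a natural density.
\end{remark}

When the reciprocals of the exponents sum to more than $1$, there is room to spare and much more is known. Almost all positive integers are of the form $x^2+y^3+z^k$ for $k=3,4,5$, by theorems of Davenport and Heilbronn \cite{DH}, Roth \cite{Roth}, and Vaughan \cite{Vau80}, respectively.

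Earlier work on \eqref{eq:main} rests on the Erd\H{o}s--Hooley function
\[\Delta(m)=\max_{t\in\R}\#\{d\mid m : t<\log d\le t+1\}.\]
Take $A=B=C=1$ for simplicity. Two representations of the same integer give a solution of
\begin{equation}\label{eq:F}
    (x_2-x_1)(x_2+x_1)=F(\by), \qquad\text{where } F(\by)=y_1^4+y_2^4-y_3^4-y_4^4.
\end{equation}
If $x_1,x_2$ lie in a dyadic range and $F(\by)\ne0$, the number of choices for them is $O(\Delta(|F(\by)|))$. This technique is due to Hooley \cite{Hooley}, and was developed for sums of powers by Tenenbaum \cite{Ten86} and Robert \cite{Robert}. Koukoulopoulos and Tao \cite{KT} showed that the mean value of $\Delta$ up to $N$ is at most a power of $\log\log N$. Refining their work, de la Bret\`eche and Tenenbaum \cite{BT23,BT24} showed that
\[\gg N/(\log\log N)^{5/2}\]
integers up to $N$ are represented, which is the best earlier bound that we know of. The mean value of $\Delta$ is unbounded, and indeed exceeds $(\log\log N)^{1.35}$ for large $N$ \cite{FKT}. So no estimate for that mean value can give Theorem \ref{thm:density} by this route.

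We instead restrict the $y_i$ to a set of positive density, and make use of the location of the divisor $x_1+x_2$ in \eqref{eq:F}. Theorem \ref{thm:density} is a short deduction from the following estimate.

\begin{theorem}\label{thm:congruence}
    There are sets $\Y=\Y(P)\subset[1,P]\cap\Z$ with the following properties as $P\to\infty$.
    \begin{enumerate}[label=(\roman*)]
        \item For fixed $s\ge1$, every residue class modulo $s$ contains $\gg_s P$ elements of $\Y$.
        \item For fixed $c\ge1$ and $P^2/c\le D\le cP^2$,
        \[\sum_{D<d\le 2D}\#\{\by\in\Y^4 : y_1^4+y_2^4\equiv y_3^4+y_4^4 \ (\mathrm{mod}\ d)\}\ll_c P^4.\]
    \end{enumerate}
\end{theorem}

The diagonal solutions show that (ii) is best possible. Its proof has three parts.

First, we prove (ii) for $D$ smaller than $P^2$ by a power of $\log P$. A prime factor $p$ of $y$ acts on the fractions $a/q$ by $a\mapsto ap^4$, and averaging over $p$ damps all but a few multiplicative characters. We count the exceptional characters by Linnik's device of applying the large sieve to a high power.

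Second, we show that moduli near $P^2$ with unusually few prime factors contribute a negligible amount. Fractions with such denominators occupy a small part of the unit circle, and the fourth moment of our Weyl sums cannot concentrate on a small set.

Third, we treat the remaining solutions. For these, both $d$ and $F(\by)/d$ have many prime factors, so $F(\by)$ lies in a sparse set. On any such set we can trade divisors near $P^2$ for somewhat smaller ones, at a negligible cost, and the first part then applies.

The use of variables with prime factors in prescribed intervals is familiar from work of Vaughan \cite{Vau86} and of Matom\"aki and Radziwi\l\l\ \cite{MR}. Other borrowed ideas are credited where they appear.

\subsection{Organization}

We collect standard tools and some estimates for the values of $F$ in \S\ref{sec:prelim}. The set $\Y$ is defined in \S\ref{sec:sums}, which contains the first two parts of the argument. The comparison of divisor counts needed for the third part is the subject of \S\ref{sec:divisors}. Theorems \ref{thm:density} and \ref{thm:congruence} are proved in \S\ref{sec:proofs}, and Example \ref{ex:111} is worked out in \S\ref{sec:examples}.

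\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation}

Throughout, $P$ is sufficiently large and
\[L=\log P.\]
The letter $p$ denotes a prime, $e(\alpha)=\exp(2\pi i\alpha)$, and $q\sim Q$ means $Q<q\le2Q$. The functions $\tau,\omega,\varphi,\mu$ have their usual meanings. An arithmetic function is evaluated at a negative integer by taking the absolute value of that integer. A sum $\sum^*_{a\bmod q}$ runs over reduced residues. With $F$ as in \eqref{eq:F}, a sum $\sum'_{\by\le U}$ runs over integer vectors $\by\in[1,U]^4$ with $F(\by)\ne0$. Norms $\|\cdot\|_2$ and $\|\cdot\|_4$ are taken on $\R/\Z$. Implied constants may depend on the fixed parameters $A,B,C,s,c,\eps,\kappa,r$, but never on $P$.

\subsection{Standard tools}

The following is due to Greaves \cite{Greaves}; see also \cite{SW}.

\begin{lemma}\label{lem:paucity}
    There is an absolute constant $\delta>0$ such that $F(\by)=0$ has $O(U^{2-\delta})$ solutions $\by\in[1,U]^4$ with $\{y_1,y_2\}\ne\{y_3,y_4\}$. In particular, it has $O(U^2)$ solutions in all.
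\end{lemma}

We use both forms of the large sieve \cite[Chapter 7]{IK}. For complex numbers $a_n$ and $Q,X\ge1$,
\begin{equation}\label{eq:largesieve}
    \sum_{q\le Q}\ \sumstar_{a\bmod q}\Big|\sum_{n\le X}a_ne(an/q)\Big|^2+\sum_{q\le Q}\ \sum_{\substack{\psi\bmod q\\ \text{primitive}}}\Big|\sum_{n\le X}a_n\psi(n)\Big|^2\ll(X+Q^2)\sum_{n\le X}|a_n|^2.
\end{equation}
We also use the inequality behind Gallagher's proof of it \cite{Gallagher}: if $f$ is continuously differentiable on a compact interval $I$, then
\begin{equation}\label{eq:sobolev}
    \max_I|f|^2\le\frac1{|I|}\int_I|f|^2+2\int_I|ff'|.
\end{equation}

Finally, we need the fundamental lemma of the sieve \cite[Chapter 6]{IK} in the following form.

\begin{lemma}\label{lem:fundamental}
    Let $\mathcal A$ be a finite set, let $\PP$ be a set of primes not exceeding $X$, and let $\mathcal A_p\subset\mathcal A$ for $p\in\PP$. For squarefree $d$ composed of primes in $\PP$, write $|\bigcap_{p\mid d}\mathcal A_p|=\gamma(d)T+R_d$, where $T\ge0$ and $\gamma$ is multiplicative with $0\le\gamma(p)\le\min(c/p,1-1/c)$. If $\log D/\log X$ is large enough in terms of $c$, then the number of elements of $\mathcal A$ lying in no $\mathcal A_p$ is
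    \[\theta\,T\prod_{p\in\PP}(1-\gamma(p))+O\Big(\sum_{d\le D}|R_d|\Big)\]
    for some $\theta\in[\frac12,2]$.
\end{lemma}

\subsection{Values of the quartic form}

Let $\rho(d)$ be the proportion of $\by\in(\Z/d\Z)^4$ with $d\mid F(\by)$. This is a multiplicative function, and
\begin{equation}\label{eq:boxcount}
    \#\{\by\in[1,U]^4 : d\mid F(\by)\}\le(2U)^4\rho(d)\qquad(d\le U).
\end{equation}

\begin{lemma}\label{lem:rho}
    We have $\rho(p)=1/p+O(1/p^2)$ and $\rho(p^k)\ll k/p^k$. Moreover, $\sum_{d\sim D}\rho(d)\ll1$ for $D\ge1$.
\end{lemma}

\begin{proof}
    The first estimate follows from orthogonality and the Gauss sum bound $|\sum_{y\bmod p}e(ay^4/p)|\le3\sqrt p$ for $p\nmid a$. A unit modulo $p^k$ has at most $8$ fourth roots, so the solutions with some coordinate prime to $p$ contribute at most $32/p^k$ to $\rho(p^k)$. The other solutions contribute $p^{-4}$ if $k\le4$, and $p^{-4}\rho(p^{k-4})$ if $k>4$. Induction gives the second estimate. Together these show that $d\rho(d)=\sum_{n\mid d}h(n)$ for a function $h$ with $\sum_n|h(n)|/n<\infty$, which gives the last estimate.
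\end{proof}

The next lemma uses Landreau's factorization argument \cite{Landreau}.

\begin{lemma}\label{lem:landreau}
    Fix $\kappa\ge1$. Let $G$ be multiplicative, with $1\le G(p)\le2^\kappa$ and $G(p^k)=(k+1)^\kappa$ for $k\ge2$. For $U\ge2$ we have
    \[\sumprime_{\by\le U}G(F(\by))\ll U^4\exp\bigg(O\Big(\sum_{p\le U}\frac{G(p)-1}p\Big)\bigg).\]
\end{lemma}

\begin{proof}
    Let $m=|F(\by)|$, so that $1\le m\le U^5$. Consider the prime powers $p^k\,\|\,m$. Those not exceeding $U^{1/2}$ can be grouped greedily into products of size at most $U$, all but one of which exceed $U^{1/2}$. Hence $m$ is a product of at most $10$ pairwise coprime factors, each of which is either at most $U$ or a prime power. For a prime power $p^k\mid m$ we have $p^{\lfloor k/5\rfloor}\le U$ and $G(p^k)\le10^\kappa G(p^{\lfloor k/5\rfloor})$. The function $G_0=G^{10}*\mu$ is nonnegative, so
    \[G(m)\ll\max_{d\mid m,\ d\le U}G(d)^{10}\le\sum_{d\mid m,\ d\le U}G_0(d).\]
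    By \eqref{eq:boxcount} and Lemma \ref{lem:rho}, the sum in question is therefore
    \[\ll U^4\prod_{p\le U}\big(1+(G(p)^{10}-1)\rho(p)+O(p^{-2})\big).\qedhere\]
\end{proof}

In particular, we may fix a positive integer $K_0$ such that
\begin{equation}\label{eq:tau}
    \sumprime_{\by\le U}\tau(F(\by))\ll U^4L^{K_0}\qquad(2\le U\le P).
\end{equation}

For sharper estimates we compare $F(\by)$ with a random squarefree integer, using the model of \cite{FKT}.

\begin{definition}\label{def:random}
    Let $W=P^{1/(\log L)^2}$. Let $\bn$ be the random product of primes $p\le W$ in which each $p$ is included independently with probability $1/(p+1)$. For $X\le W$, let $\bn_X$ be the product of the primes $p\le X$ dividing $\bn$.
\end{definition}

Each possible value $a$ of $\bn$ has probability $a^{-1}\prod_{p\le W}(1+1/p)^{-1}\asymp1/(a\log W)$. The following is a crude form of the bounds in \cite{NT,BT24}.

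\begin{lemma}\label{lem:transfer}
    Fix $\kappa\ge1$ and $\eps>0$. Let $f\ge0$ satisfy $f(1)\le1$ and $f(ab)\le f(a)\tau(b)^\kappa$ for coprime $a,b$. Then, uniformly in $f$,
    \[\sumprime_{\by\le P}f(F(\by))\ll P^4\big(L^\eps\,\E f(\bn)+L^{-1}\big).\]
\end{lemma}

\begin{proof}
    Write $|F(\by)|=ab$, where $a$ is the product of the primes $p\le W$ with $p\,\|\,F(\by)$. Then $a$ and $b$ are coprime. Apply Lemma \ref{lem:landreau} twice. The first time, take $G(p)=p^{1/\log W}$ for $p\le W$ and $G(p)=1$ otherwise. The second time, take $G(p)=1$ for $p\le W$ and $G(p)=2^r$ otherwise, where $r\ge1$ is fixed. This gives
    \[\sumprime_{\by\le P}a^{1/\log W}\ll P^4,\qquad\sumprime_{\by\le P}\tau(b)^r\ll P^4(\log L)^{O(1)}.\]
    So the proportion of $\by$ with $a>P^{1/10}$ or $\tau(b)^\kappa>L^{\eps/2}$ is smaller than any fixed power of $1/L$. Since $f\le\tau^\kappa$, Cauchy's inequality and Lemma \ref{lem:landreau} show that these $\by$ contribute $O(P^4/L)$.

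    For the other $\by$ we have $f(F(\by))\le L^{\eps/2}f(a)$. It remains to show that each $a\le P^{1/10}$ arises from $O(P^4L^{\eps/2}/(a\log W))$ vectors $\by$. Put $\gamma(p)=\rho(p)-\rho(p^2)$, so that $\gamma(p)<1$ and $\gamma(p)=1/p+O(1/p^2)$. For squarefree $d\le P^{1/2}$, the number of $\by\in[1,P]^4$ with $p\,\|\,F(\by)$ for every $p\mid d$ is $\gamma(d)P^4+O(d^2P^3)$. Start from the $\by$ with $p\,\|\,F(\by)$ for every $p\mid a$, and sift out those with $p\,\|\,F(\by)$ for some other $p\le W$. Lemma \ref{lem:fundamental} with $D=P^{1/10}$ leaves
    \[\ll\gamma(a)P^4\prod_{p\le W,\ p\nmid a}(1-\gamma(p))+a^2P^{33/10}\ll\frac{P^4}{a\log W}\Big(\frac a{\varphi(a)}\Big)^{O(1)}\]
    vectors. This suffices, as $a/\varphi(a)\ll\log L$.
\end{proof}

\section{Exponential sums}
\label{sec:sums}

With $K_0$ as in \eqref{eq:tau}, set
\[K_1=12(K_0+10),\qquad K=3K_1+266,\qquad J=10^4K,\qquad Z=L^{1/10^4}.\]
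For $1\le j\le J$, let $I_j$ be the set of primes in $(Z^j,Z^{j+1}]$. Mertens' theorem gives
\begin{equation}\label{eq:mertens}
    \sum_{p\in I_j}\frac1p=\log\Big(1+\frac1j\Big)+o(1).
\end{equation}

\begin{definition}\label{def:Y}
    Let $\Y$ be the set of positive integers $y\le P$ which have exactly one prime factor, counted with multiplicity, in each of $I_1,\dots,I_J$. Put
    \[S(\alpha)=\sum_{y\in\Y}e(\alpha y^4),\qquad\fA(q)=\frac1q\sumstar_{a\bmod q}|S(a/q)|^4,\qquad\NN(d)=\#\{\by\in\Y^4 : d\mid F(\by)\}.\]
\end{definition}

By orthogonality,
\begin{equation}\label{eq:NA}
    \NN(d)=\frac1d\sum_{a\bmod d}|S(a/d)|^4=\sum_{qn=d}\frac{\fA(q)}n.
\end{equation}
Let $\W_j$ be the set of positive integers with no prime factor in $I_j$ and exactly one, counted with multiplicity, in each other $I_i$. For every $j$ we then have
\begin{equation}\label{eq:decomp}
    S(\alpha)=\sum_{p\in I_j}S_p(p^4\alpha),\qquad\text{where } S_p(\alpha)=\sum_{w\in\W_j,\ w\le P/p}e(\alpha w^4).
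\end{equation}

\subsection{Small and intermediate moduli}

\begin{lemma}\label{lem:small}
    We have $\sum_{q\le P/2}\fA(q)\ll P^4$.
\end{lemma}

\begin{proof}
    Since $\sum_{n\sim X}1/n\ge1/4$ for $X\ge1$, equation \eqref{eq:NA} bounds the sum by $4\sum_{d\sim P/2}\NN(d)$. Now use \eqref{eq:boxcount} and Lemma \ref{lem:rho}.
\end{proof}

To go further we need a second moment estimate and a count of exceptional characters.

\begin{lemma}\label{lem:nu}
    Let $\nu(q)$ be the number of pairs $w,w'\in[1,U]$ with $w^4\equiv w'^4\pmod q$, and let $q_0^2$ be the largest square dividing $q$. Then $\nu(q)\le2\tau(q)^3(U+U^2q_0/q)$.
\end{lemma}

\begin{proof}
    Fix $g=\gcd(q,w^4)=\gcd(q,w'^4)$, and let $g_1$ be the least positive integer with $g\mid g_1^4$. Then $w=g_1u$ and $w'=g_1u'$ for integers $u,u'$. The integer $(g_1^4/g)u^4$ is prime to $q/g$, so $u'^4\equiv u^4\pmod{q/g}$ with $u$ a unit. There are at most $2\cdot4^{\omega(q)}\le2\tau(q)^2$ fourth roots of unity modulo $q/g$. Hence this value of $g$ accounts for at most
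    \[2\tau(q)^2\,\frac U{g_1}\Big(\frac{Ug}{g_1q}+1\Big)\]
    pairs. Finally, $g/g_1^2\le q_0$ because $k-2\lceil k/4\rceil\le\lfloor k/2\rfloor$ for every $k\ge0$.
\end{proof}

\begin{lemma}\label{lem:characters}
    Let $M\ge L^{25}$, and let $\PP$ be a set of primes in $(M,2M]$. Let $b(q)$ be the number of characters $\chi$ modulo $q$ with $|\sum_{p\in\PP}\chi(p)^4|>2M^{23/24}$. For $1\le Q\le P^2$ we have
    \[\max_{q\sim Q}b(q)\ll M^{1/8}Q^{1/4+\eps}\qquad\text{and}\qquad\sum_{q\sim Q}b(q)\tau(q)^6\ll M^{1/8}QL^{255}.\]
\end{lemma}

\begin{proof}
    Let $\mathcal B$ be the set of primitive characters $\psi$ with $|\sum_{p\in\PP}\psi(p)|>M^{23/24}$, where the conductor $f_\psi$ is allowed to be $1$. Given $1\le R\le2P^2$, let $k$ be the least positive integer with $M^k\ge R^2$. Then $M^k\le MR^2$ and $2k\le 2L\le M^{1/24}$. Write $(\sum_{p\in\PP}\psi(p))^k=\sum_{n\le(2M)^k}a_n\psi(n)$, where $\sum a_n^2\le k!\,M^k$. The large sieve \eqref{eq:largesieve} gives
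    \begin{equation}\label{eq:badcount}
        \#\{\psi\in\mathcal B : f_\psi\le R\}\ll\frac{(2M)^kk!\,M^k}{M^{23k/12}}\le(2kM^{1/12})^k\le M^{k/8}\le M^{1/8}R^{1/4}.
    \end{equation}

    Suppose $\chi$ is counted by $b(q)$, and let $\psi$ be the primitive character inducing $\chi^4$. The sums of $\psi$ and $\chi^4$ over $\PP$ differ by at most $\omega(q)\le M^{23/24}$, so $\psi\in\mathcal B$. Each $\psi$ arises from at most $2\tau(q)^2$ characters $\chi$. Thus
    \[b(q)\le2\tau(q)^2\,\#\{\psi\in\mathcal B : f_\psi\mid q\},\]
    and the first claim follows from \eqref{eq:badcount}. Since $\sum_{n\le X}\tau(n)^8\ll X(\log2X)^{255}$, we also get
    \[\sum_{q\sim Q}b(q)\tau(q)^6\ll QL^{255}\sum_{\psi\in\mathcal B,\ f_\psi\le2Q}\frac{\tau(f_\psi)^8}{f_\psi}.\]
    The last sum is $O(M^{1/8})$, by \eqref{eq:badcount} and a dyadic decomposition.
\end{proof}

\begin{proposition}\label{prop:middle}
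    For $P/2\le Q\le P^2L^{-K}$ we have $\sum_{q\sim Q}\fA(q)\ll P^4L^{-2}$.
\end{proposition}

\begin{proof}
    Use \eqref{eq:decomp} with $j=10^4K_1$. Split $I_j$ into $O(\log L)$ sets $\PP\subset(M,2M]$, where $L^{K_1}\le M\le L^{K_1+1}$. Fix one of them, put $U=P/M$, and note that $Q\le U^2$. Define
    \[h(\alpha)=\max_{u\le U}\Big|\sum_{w\in\W_j,\ w\le u}e(\alpha w^4)\Big|,\]
    so that $|S_p|\le h$ for $p\in\PP$. By H\"older's inequality, it suffices to prove
    \begin{equation}\label{eq:middlegoal}
        \sum_{q\sim Q}\frac1q\sumstar_{a\bmod q}\Big(\sum_{p\in\PP}h(ap^4/q)\Big)^4\ll P^4L^{-3}.
    \end{equation}

    Detecting the condition $w\le u$ with additive characters, we have
    \[h(\alpha)\le\int_{-1/2}^{1/2}\min(U,|\beta|^{-1})\,\Big|\sum_{w\in\W_j,\ w\le U}e(\alpha w^4+\beta w)\Big|\,d\beta.\]
    The weight has integral $O(L)$. So Minkowski's inequality and orthogonality give, for any integer $n$,
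    \begin{equation}\label{eq:hmoments}
        \frac1q\sum_{a\bmod q}h(a/q)^2\ll L^2\nu(q),\qquad\frac1q\sum_{a\bmod q}h(an/q)^4\ll L^4\,\#\{\by\in[1,U]^4 : q\mid nF(\by)\}.
    \end{equation}
    If $n=1$ or $n=p^4$, then $\tau(nm)\le5\tau(m)$. In these cases Lemma \ref{lem:paucity} and \eqref{eq:tau} yield
    \begin{equation}\label{eq:apriori}
        \sum_{q\sim Q}\frac1q\sum_{a\bmod q}h(an/q)^4\ll L^4(QU^2+U^4L^{K_0})\ll U^4L^{K_0+4}.
    \end{equation}

    Each $q$ has $O(L)$ prime factors. By H\"older's inequality and \eqref{eq:apriori}, the primes $p\mid q$ contribute $O(MU^4L^{K_0+7})$ to \eqref{eq:middlegoal}, which is acceptable.

    For the other primes, put $H(a)=h(a/q)^2$ and $\widehat H(\chi)=\sum^*_{a\bmod q}H(a)\overline\chi(a)$. Cauchy's inequality and Parseval's identity on $(\Z/q\Z)^\times$ give
    \begin{align*}
        \sumstar_{a\bmod q}\Big(\sum_{p\in\PP,\ p\nmid q}h(ap^4/q)\Big)^4
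        &\le M^2\sumstar_{a\bmod q}\Big(\sum_{p\in\PP,\ p\nmid q}H(ap^4)\Big)^2\\
        &=\frac{M^2}{\varphi(q)}\sum_{\chi\bmod q}|\widehat H(\chi)|^2\Big|\sum_{p\in\PP}\chi(p)^4\Big|^2\\
        &\le4M^{4-1/12}\sumstar_{a\bmod q}H(a)^2+\frac{M^4b(q)}{\varphi(q)}\Big(\sumstar_{a\bmod q}H(a)\Big)^2.
    \end{align*}
    Divide by $q$ and sum over $q\sim Q$. By \eqref{eq:apriori}, the first term contributes $O(P^4M^{-1/12}L^{K_0+4})=O(P^4L^{-6})$. By \eqref{eq:hmoments} and the bound $q/\varphi(q)\ll L$, the second contributes $O(M^4L^5\sum_{q\sim Q}b(q)\nu(q)^2)$. Since $\sum_{q\sim Q}q_0^2\ll Q^{3/2}$, Lemmas \ref{lem:nu} and \ref{lem:characters} show that
    \[\sum_{q\sim Q}b(q)\nu(q)^2\ll M^{1/8}\big(U^2QL^{255}+U^4Q^{-1/5}\big).\]
    The second term therefore contributes
    \[\ll M^3L^{260}\big(P^2Q+P^{19/5}\big)\ll P^4L^{3K_1+263-K}=P^4L^{-3}.\qedhere\]
\end{proof}

\subsection{Large moduli}

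We first show that the fourth moment cannot concentrate on a small set. The proof uses the congruence modulo $p^4$ from Vaughan's iterative method \cite{Vau86}. As in Wooley's work on fractional moments \cite{Wooley}, the congruence comes from periodicity alone.

\begin{lemma}\label{lem:concentration}
    Let $P^{1/2}\le U\le P$. Let $\W\subset[1,U]$ be a set of integers, each having exactly one prime factor in $I_{16}$, and put $g(\alpha)=\sum_{w\in\W}e(\alpha w^4)$. For every measurable set $E\subset\R/\Z$,
    \[\int_E|g(\alpha)|^4\,d\alpha\ll U^2\big(Z^{100}|E|+Z^{-16}\big).\]
\end{lemma}

\begin{proof}
    In this proof $p$ runs over $I_{16}$, so $Z^{16}<p\le Z^{17}$. Write $g=\sum_pg_p$, where $g_p$ consists of the terms with $p\mid w$. Lemma \ref{lem:paucity} gives $\|g_p\|_4^4\ll U^2/p^2$. Put $\lambda=Z^{25}U^{1/2}$.

    The points of $E$ with $|g|\le2\lambda$ contribute $O(U^2Z^{100}|E|)$. The points with $|g|\le2\max_p|g_p|$ contribute at most $16\sum_p\|g_p\|_4^4\ll U^2Z^{-16}$.

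    At every other point we have $|g|\le2(|g|-\lambda)$, and $|g|\le2|g-g_p|$ for all $p$. By \eqref{eq:mertens}, the number $\sigma=\sum_p1/p$ satisfies $1\ll\sigma\le1$. Thus $|g|\le\sum_p(\sigma p)^{-1}p|g_p|$, where the weights $(\sigma p)^{-1}$ sum to $1$. Jensen's inequality now gives
    \[|g|^4\ll\sum_p\frac1p|g-g_p|^2\,\Phi_p,\qquad\text{where }\Phi_p=\max(p|g_p|-\lambda,0)^2.\]
    It suffices to show that $\int_0^1|g-g_p|^2\Phi_p\ll U^2Z^{-16}$ for each $p$.

    The function $\Phi_p$ has period $p^{-4}$. So when $|g-g_p|^2$ is expanded, only frequencies divisible by $p^4$ contribute to the integral. Hence
    \[\int_0^1|g-g_p|^2\Phi_p\le U\int_0^1\Phi_p+\|\Psi_p\|_2\|\Phi_p\|_2,\]
    where $\Psi_p(\alpha)$ is the sum of $e(\alpha(w^4-w'^4))$ over distinct $w,w'\in\W$ with $p\nmid ww'$ and $w^4\equiv w'^4\pmod{p^4}$. There are $O(U^2/p^4)$ such pairs, so Lemma \ref{lem:paucity} gives
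    \[\|\Psi_p\|_2^2\ll U^2/p^4+U^{2-\delta}\ll U^2/p^4.\]
    From $\Phi_p\le p^2|g_p|^2$ we get $\|\Phi_p\|_2\ll pU$. From $\Phi_p\le p^4|g_p|^4/\lambda^2$ we get $\int_0^1\Phi_p\ll p^2UZ^{-50}$. Altogether,
    \[\int_0^1|g-g_p|^2\Phi_p\ll U^2\big(p^2Z^{-50}+p^{-1}\big)\ll U^2Z^{-16}.\qedhere\]
\end{proof}

\begin{definition}\label{def:lean}
    A positive integer $q$ is \textit{lean} if $\omega(q)\le\frac23\log L$ and $p^2\nmid q$ for all $p\in I_1\cup\dots\cup I_J$.
\end{definition}

Every divisor of a lean integer is lean. We have the standard bound $\sum_{q\le X}(2/3)^{\omega(q)}\ll X(\log X)^{-1/3}$, and $\frac23\log\frac32-\frac13<-\frac1{20}$. It follows that
\begin{equation}\label{eq:leancount}
    \#\{q\le X : q\text{ is lean}\}\ll XL^{-1/20}\qquad(X\ge P^{1/2}).
\end{equation}

In the next proof we use \eqref{eq:decomp} to shorten the sum until the fractions $a/q$ are spaced at its natural scale. Rescalings of this kind appear in work of Liu and Zhao \cite{LZ} and of Br\"udern and Wooley \cite{BW}.

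\begin{proposition}\label{prop:large}
    Fix $c\ge1$. For $P^2L^{-K}\le Q\le cP^2$ we have
    \[\sum_{q\sim Q,\ q\text{ lean}}\fA(q)\ll P^4/Z.\]
\end{proposition}

\begin{proof}
    Let $j$ be the least positive integer other than $16$ with $Z^{2j}\ge P^2/Q$. Then $j\le J$, and
    \begin{equation}\label{eq:psize}
        P^2/Q\le p^2\ll Z^6P^2/Q\qquad(p\in I_j).
    \end{equation}
    For lean $q$, H\"older's inequality together with \eqref{eq:decomp} and \eqref{eq:mertens} gives
    \begin{equation}\label{eq:holder}
        |S(a/q)|^4\ll\sum_{p\in I_j,\ p\nmid q}p^3|S_p(ap^4/q)|^4+(\log L)^3\sum_{p\in I_j,\ p\mid q}|S_p(ap^4/q)|^4.
    \end{equation}
    Fix $p\in I_j$ and put $U=P/p$, so that $U^2\le Q$. The trigonometric polynomial $T=S_p^2$ has frequencies in $[1,2U^4]$. Lemma \ref{lem:paucity} gives $\|T\|_2\ll U$, and hence $\|T'\|_2\ll U^5\le Q^2U$.

    If $p\nmid q$, then $a\mapsto ap^4$ permutes the reduced residues modulo $q$. Let $E$ be the union of the intervals of length $(2Q)^{-2}$ centered at the reduced fractions $a/q$ with $q\sim Q$ lean. These intervals do not overlap, and $|E|\ll L^{-1/20}\le Z^{-116}$ by \eqref{eq:leancount}. Since $j\ne16$, Lemma \ref{lem:concentration} applies to $S_p$ and gives $\int_E|T|^2\ll U^2Z^{-16}$. By \eqref{eq:sobolev} and Cauchy's inequality,
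    \[\sum_{q\sim Q,\ q\text{ lean}}\frac1q\sumstar_{a\bmod q}|T(a/q)|^2\ll Q\int_E|T|^2+\frac1Q\int_E|TT'|\ll QU^2Z^{-8}.\]
    By \eqref{eq:psize}, the first sum in \eqref{eq:holder} thus contributes
    \[\ll\sum_{p\in I_j}\frac1p\cdot p^2QP^2Z^{-8}\ll P^4Z^{-2}.\]

    If $p\mid q$, then $q=pq'$ with $p\nmid q'$, because $q$ is lean. As $a$ runs over the reduced residues modulo $q$, the fraction $ap^4/q$ runs $p-1$ times over the reduced fractions with denominator $q'$. By \eqref{eq:largesieve},
    \[\sum_{q'\sim Q/p}\frac1{q'}\sumstar_{a\bmod q'}|T(a/q')|^2\ll\frac pQ\Big(U^4+\frac{Q^2}{p^2}\Big)U^2\le pU^4+\frac{QU^2}p\ll\frac{P^4}{p^3}.\]
    As $p>Z$, the second sum in \eqref{eq:holder} contributes $O(P^4Z^{-2}(\log L)^3)$.
\end{proof}

\begin{corollary}\label{cor:level}
    Fix $c\ge1$.
    \begin{enumerate}[label=(\roman*)]
        \item If $1\le D\le\frac12P^2L^{-K}$, then $\sum_{d\sim D}\NN(d)\ll P^4$.
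        \item The sum of $\NN(d)$ over lean $d$ with $P^2/L^2<d\le cP^2$ is $O(P^4(\log L)^2/Z)$.
    \end{enumerate}
\end{corollary}

\begin{proof}
    Summing Proposition \ref{prop:middle} over dyadic ranges gives
    \begin{equation}\label{eq:middlesum}
        \sum_{P/2<q\le P^2L^{-K}}\fA(q)\ll P^4/L.
    \end{equation}
    By \eqref{eq:NA} we have $\sum_{d\sim D}\NN(d)\ll\sum_{q\le2D}\fA(q)$. So (i) follows from \eqref{eq:middlesum} and Lemma \ref{lem:small}.

    For (ii), let $P^2/L^2\le D\le cP^2$. By \eqref{eq:NA},
    \[\sum_{d\sim D,\ d\text{ lean}}\NN(d)\le\sum_{q\le2D,\ q\text{ lean}}\fA(q)\sum_{n\sim D/q,\ n\text{ lean}}\frac1n.\]
    The inner sum is always $O(1)$. For $q\le P/2$ it is $O(L^{-1/20})$, by \eqref{eq:leancount}. Lemma \ref{lem:small}, \eqref{eq:middlesum}, and Proposition \ref{prop:large} now bound the right side by
    \[\ll P^4\big(L^{-1/20}+L^{-1}+Z^{-1}\log L\big).\]
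    Summing over $O(\log L)$ values of $D$ completes the proof.
\end{proof}

\section{Relations between divisor counts}
\label{sec:divisors}

We now compare the numbers of divisors of an integer in two nearby ranges. Fix a smooth function $\xi\colon\R\to[0,1]$ which is supported on $[-1,2]$ and equal to $1$ on $[0,\log2]$.

\begin{definition}\label{def:theta}
    Given $v\ge1$, let
    \[\Theta(n;t)=\sum_{d\mid n}\big(\xi(\log d-t)-\xi(\log d-t+v)\big),\qquad\Theta(n)=\sup_{t\in\R}|\Theta(n;t)|.\]
    For $k\in\Z$, let $\Theta_k(n)=\max_{k\le t\le k+1}|\Theta(n;t)|$, and put $\MM(n)=\sum_{k\in\Z}\Theta_k(n)^2$.
\end{definition}

We have $\Theta(1)\le1$. For coprime $a,b$,
\begin{equation}\label{eq:convolution}
    \Theta(ab;t)=\sum_{d\mid b}\Theta(a;t-\log d),\qquad\text{so}\qquad\Theta(ab)\le\Theta(a)\tau(b).
\end{equation}
We will show that $\Theta(\bn)$ has a small mean square, where $\bn$ is as in Definition \ref{def:random}. De la Bret\`eche and Tenenbaum \cite{BT12} proved results of this type when the oscillation comes from a Dirichlet character or from $\mu$. Our proof adds primes in increasing order, as in \cite{MT}, and views sets of divisors as subsets of a cube, as in \cite{FGK}.

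\begin{lemma}\label{lem:energy}
    For $2\le X\le W$ we have $\E\MM(\bn_X)\ll v\log X$.
\end{lemma}

\begin{proof}
    Put $\widehat\xi(\theta)=\int_\R\xi(t)\exp(-i\theta t)\,dt$. By \eqref{eq:sobolev} and Plancherel's theorem,
    \[\MM(n)\ll\int_\R\big(|\Theta(n;t)|^2+|\partial_t\Theta(n;t)|^2\big)\,dt\ll\int_\R(1+\theta^2)|\widehat\xi(\theta)|^2\min(1,v^2\theta^2)\Big|\sum_{d\mid n}d^{i\theta}\Big|^2d\theta.\]
    Recall that $\sum_{p\le X}p^{-1-i\theta}=\log\zeta(1+1/\log X+i\theta)+O(1)$, uniformly in $\theta$. By independence,
    \begin{align*}
        \E\Big|\sum_{d\mid\bn_X}d^{i\theta}\Big|^2&=\prod_{p\le X}\Big(1+\frac{1+2\cos(\theta\log p)}{p+1}\Big)\\
        &\ll|\zeta(1+1/\log X+i\theta)|^2\log X\ll(\theta^{-2}+\theta^2)\log X.
    \end{align*}
    The lemma follows, since $\widehat\xi$ decays rapidly and $\int_\R\min(\theta^{-2},v^2)\,d\theta=4v$.
\end{proof}

The next lemma says that the logarithms of the divisors of a random integer are unlikely to meet any translate of a sparse set many times.

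\begin{lemma}\label{lem:cube}
    Fix an integer $r\ge1$. Let $2\le X\le X'\le W$ and $\bb=\bn_{X'}/\bn_X$. For a finite set $\KK\subset\Z$, put
    \[R(b)=\max_{t\in\R}\#\{d\mid b : \lfloor t-\log d\rfloor\in\KK\}.\]
    Then
    \[\E R(\bb)^2\ll1+\frac{|\KK|^{r+1}}{(\log X)^r}\Big(\frac{\log X'}{\log X}\Big)^{2^{r+3}}.\]
\end{lemma}

\begin{proof}
    Let $b$ be a value of $\bb$ with $R(b)\ge2^r$. Choose $t$ attaining the maximum, and let $\DD_0$ be the corresponding set of divisors. For $i=1,\dots,r$, we do the following. The set $\DD_{i-1}$ has at least $2^{r-i+1}\ge2$ elements, so some prime $p_i$ divides some but not all of them. Divisibility by $p_i$ splits $\DD_{i-1}$ into two nonempty classes. Let $\DD_i$ be a class of maximal size, and choose $d_i$ in the other class. Finally, choose $d_0\in\DD_r$.

    The primes $p_1,\dots,p_r$ are distinct. The rational number $d_i/d_0$ has valuation $\pm1$ at $p_i$, and valuation $0$ at $p_1,\dots,p_{i-1}$. With $k_i=\lfloor t-\log d_i\rfloor\in\KK$, we have
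    \begin{equation}\label{eq:confine}
        |\log(d_i/d_0)-(k_0-k_i)|\le1\qquad(1\le i\le r).
    \end{equation}
    Write $b=b'p_1\cdots p_r$. Then $R(b)\le2^r\tau(b')$ and $\Pr(\bb=b)=\Pr(\bb=b')/(p_1\cdots p_r)$.

    Fix $b'$. Fix also $k_0,\dots,k_r$, the integers $\gcd(d_i,b')$ for $0\le i\le r$, and the set of pairs $(i,i')$ with $p_{i'}\mid d_i$. There are $O(|\KK|^{r+1}\tau(b')^{r+1})$ choices for these data. Given them, \eqref{eq:confine} confines $\log p_i$ to an interval of length $2$ which is determined by $p_{i+1},\dots,p_r$. By Chebyshev's bound, the sum of $1/p$ over $p>X$ with $\log p$ in such an interval is $O(1/\log X)$. Summing over $p_1$, then over $p_2$, and so on, we obtain
    \[\E R(\bb)^2\le4^r+O\Big(\frac{|\KK|^{r+1}}{(\log X)^r}\,\E\tau(\bb)^{r+3}\Big).\]
    It remains to apply Mertens' theorem to $\E\tau(\bb)^{r+3}\le\prod_{X<p\le X'}(1+2^{r+3}/p)$.
\end{proof}

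\begin{proposition}\label{prop:theta}
    For fixed $\eps>0$ and all $v\ge1$, we have $\E\Theta(\bn)^2\ll vL^\eps$.
\end{proposition}

\begin{proof}
    We may assume $\eps<1$. Put $r=\lceil2/\eps\rceil$ and $h=2^{r+3}$, so that $3/h\le\eps$. For $0\le i\le h$, let $X_i=\min(W,\exp(L^{i/h}))$. Then $\bn_{X_0}$ divides $2$, and $\bn_{X_h}=\bn$.

    Fix $i<h$ and condition on the value $a$ of $\bn_{X_i}$. The quotient $\bb=\bn_{X_{i+1}}/\bn_{X_i}$ is independent of $\bn_{X_i}$. Define $\lambda\ge0$ and $\KK$ by
    \[\lambda^2=L^\eps\MM(a)/\log X_i,\qquad\KK=\{k\in\Z : \Theta_k(a)>\lambda\}.\]
    Then $|\KK|\le L^{-\eps}\log X_i$. Since $\log X_i\le L$ and $\log X_{i+1}\le L^{1/h}\log X_i$, Lemma \ref{lem:cube} gives
    \[\E R(\bb)^2\ll1+L^{2-\eps r}\ll1,\]
    uniformly in $a$. We also have $\E\tau(\bb)^2\ll L^{3/h}\le L^\eps$. Splitting the sum in \eqref{eq:convolution} according to whether $\lfloor t-\log d\rfloor\in\KK$, we find
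    \[\Theta(a\bb)\le\Theta(a)R(\bb)+\lambda\tau(\bb).\]
    Square this, and average over $\bb$ and then over $a$. Lemma \ref{lem:energy} gives
    \[\E\Theta(\bn_{X_{i+1}})^2\ll\E\Theta(\bn_{X_i})^2+vL^{2\eps}.\]
    The number $h$ of steps depends only on $\eps$, so $\E\Theta(\bn)^2\ll vL^{2\eps}$. Now replace $\eps$ by $\eps/2$.
\end{proof}

\section{Proofs of main theorems}
\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:congruence}}

Let $\omega^*(m)=\omega(m)+\#\{p : p^2\mid m\}$. For all positive integers $d,d'$ we have
\begin{equation}\label{eq:omegastar}
    \omega(d)+\omega(d')\le\omega^*(dd').
\end{equation}
Call a nonzero integer $m$ \textit{exceptional} if at least one of the following holds:
\begin{enumerate}[label=(\alph*)]
    \item $\omega^*(m)>\frac43\log L$;
    \item $p^2\mid m$ for some $p\in I_1\cup\dots\cup I_J$;
    \item $|m|\le P^4/L$.
\end{enumerate}

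\begin{lemma}\label{lem:exceptional}
    The number of $\by\in[1,P]^4$ for which $F(\by)$ is exceptional is $O(P^4/Z)$.
\end{lemma}

\begin{proof}
    For (a), apply Lemma \ref{lem:transfer} to the multiplicative function $f=(4/3)^{\omega^*}\le\tau$. We have $\E f(\bn)\ll L^{1/3}$ and $\frac13-\frac43\log\frac43<-\frac1{20}$, so (a) holds for $O(P^4L^{-1/20})$ vectors. By \eqref{eq:boxcount} and Lemma \ref{lem:rho}, (b) holds for $O(P^4\sum_{p>Z}p^{-2})$ vectors. Given $y_2,y_3,y_4$, condition (c) confines $y_1^4$ to an interval of length $2P^4/L$, which leaves $O(PL^{-1/4})$ values of $y_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:congruence}]
    Take $\Y$ as in Definition \ref{def:Y}. Each of its elements is uniquely of the form $p_1\cdots p_Jw$, where $p_j\in I_j$ and $w$ has no prime factor in $(Z,Z^{J+1}]$. For large $P$ we have $Z>s$. So, given the $p_j$, prescribing the class of the element modulo $s$ amounts to prescribing that of $w$. By Lemma \ref{lem:fundamental} with $D=P^{1/2}$, there are $\gg P/(p_1\cdots p_J)$ suitable $w$. Summing over the $p_j$ with \eqref{eq:mertens} proves (i).

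    For (ii), we must count pairs $(\by,d)$ with $\by\in\Y^4$, $d\sim D$, and $d\mid F(\by)$. By Lemma \ref{lem:paucity}, there are $O(DP^2)=O(P^4)$ pairs with $F(\by)=0$.

    Suppose that $m=F(\by)$ is nonzero and not exceptional, and write $|m|=dd'$. Since $P^4/L<|m|\le2P^4$, both $d$ and $d'$ lie in $(P^2/L^2,2cP^2]$. Conditions (a) and (b) fail, so by \eqref{eq:omegastar} at least one of $d,d'$ is lean. Given $\by$, each of $d,d'$ determines the other. By Corollary \ref{cor:level}(ii), there are $O(P^4(\log L)^2/Z)$ such pairs.

    Finally, suppose that $m=F(\by)$ is exceptional. Take $v=(K+1)\log L$ in Definition \ref{def:theta}, and put $D'=DL^{-K-1}$. Then
    \begin{equation}\label{eq:trade}
        \#\{d\sim D : d\mid m\}\le\sum_{d\mid m}\xi\Big(\log\frac dD\Big)\le\Theta(m)+\sum_{d\mid m}\xi\Big(\log\frac d{D'}\Big).
    \end{equation}
    The last sum only involves $D'/4<d\le8D'$. By Corollary \ref{cor:level}(i), its total over $\by\in\Y^4$ is $O(P^4)$. In view of \eqref{eq:convolution}, Lemma \ref{lem:transfer} applies to $f=\Theta^2$. Together with Proposition \ref{prop:theta}, it gives
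    \[\sumprime_{\by\le P}\Theta(F(\by))^2\ll P^4L^\eps\]
    for every fixed $\eps>0$. By Cauchy's inequality and Lemma \ref{lem:exceptional}, the total of $\Theta(F(\by))$ over those $\by$ with $F(\by)$ exceptional is $O(P^4(L^\eps/Z)^{1/2})$. Taking $\eps=10^{-4}$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:density}}

\begin{proof}[Proof of Theorem \ref{thm:density}]
    Define $P$ by $(4A+B+C)P^4=N$, and let $(x_0,y_0,z_0)$ be a solution of the congruence. Let $R(n)$ count the solutions of \eqref{eq:main} with
    \[x\sim P^2,\qquad y,z\in\Y,\qquad(x,y,z)\equiv(x_0,y_0,z_0)\pmod s.\]
    If $R(n)>0$, then $n$ is represented, $n\le N$, and $n\equiv n_0\pmod s$. Theorem \ref{thm:congruence}(i) gives $\sum_nR(n)\gg P^4$. By Cauchy's inequality, it suffices to show that $\sum_nR(n)^2\ll P^4$.

    Put $f(\alpha)=\sum_{x\sim P^2}e(\alpha x^2)$. Dropping the congruence conditions, we have
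    \[\sum_nR(n)^2\le\int_0^1|f(A\alpha)S(B\alpha)S(C\alpha)|^2\,d\alpha\le\max_{b\in\{B,C\}}\int_0^1|f(A\alpha)|^2|S(b\alpha)|^4\,d\alpha.\]
    The last integral counts the solutions of
    \[A(x_2-x_1)(x_2+x_1)=bF(\by),\qquad x_1,x_2\sim P^2,\quad\by\in\Y^4.\]
    A solution is determined by $\by$ and $x_1+x_2$. Let $g=\gcd(x_1+x_2,b)$. Then $d=(x_1+x_2)/g$ divides $F(\by)$ and satisfies $d\sim2P^2/g$. So the number of solutions is at most
    \[\sum_{g\mid b}\ \sum_{d\sim2P^2/g}\NN(d),\]
    which is $O(P^4)$ by Theorem \ref{thm:congruence}(ii).
\end{proof}

\section{An explicit example}
\label{sec:examples}

We verify the claims of Example \ref{ex:111}, where $A=B=C=1$. Positive lower density is the case $s=1$ of Theorem \ref{thm:density}. The number of triples of positive integers with $y\le z$ and $x^2+y^4+z^4\le N$ is asymptotic to $\frac12\Gamma(\frac32)\Gamma(\frac54)^2N$. The constant is $0.3640\ldots$, which bounds the upper density.

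It remains to decide which positive integers $n$ are values of $x^2+y^4+z^4$ on $\Z_p^3$.

\subsection{Odd primes}

Modulo $p$ there are $(p+1)/2$ squares and at least $(p+3)/4$ fourth powers. By the Cauchy--Davenport theorem, $x^2+y^4+z^4$ takes every value modulo $p$. It also takes the value $0$ at a nonzero triple, because the smooth genus one curve $x^2+y^4+z^4=0$ in $\mathbb P(2,1,1)$ has an $\mathbb F_p$-point by Hasse's bound. Hensel's lemma applies at every nonzero triple, so every $n$ is a value on $\Z_p^3$.

\subsection{\texorpdfstring{$p=2$}{p=2}}

The values of $x^2+y^4+z^4$ modulo $16$ are $0,1,2,3,4,5,6,9,10,11$. The squares of units fill $1+8\Z_2$, and their fourth powers fill $1+16\Z_2$. Hence every $n\equiv1,2,3,5,6,9,10,11\pmod{16}$ is a value on $\Z_2^3$. So is every $n\equiv4\pmod{16}$, since then $n$ or $n-2^4$ is a square in $\Z_2$.

If $16\mid n$, then any solution has $4\mid x$ and $y,z$ even. In this case $n$ is a value if and only if $n/16$ is. Thus the positive integers which are not values on $\Z_2^3$ are exactly those in \eqref{eq:excluded}.

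A progression whose positive members all have the form \eqref{eq:excluded} therefore contains no represented integer. Any other progression contains an integer which is a value on $\Z_p^3$ for all $p$. The congruence in Theorem \ref{thm:density} is then soluble, and a positive proportion of the progression is represented.

\begin{thebibliography}{FGK23}

\bibitem[BT12]{BT12}
R. de la Bret\`eche and G. Tenenbaum, \emph{Oscillations localis\'ees sur les diviseurs}, J. Lond. Math. Soc. (2) \textbf{85} (2012), 669--693.

\bibitem[BT23]{BT23}
R. de la Bret\`eche and G. Tenenbaum, \emph{Note on the mean value of the Erd\H{o}s--Hooley Delta-function}, arXiv:2309.03958.

\bibitem[BT24]{BT24}
R. de la Bret\`eche and G. Tenenbaum, \emph{Mean values of arithmetic functions and application to sums of powers}, arXiv:2403.19320.

\bibitem[BW23]{BW}
J. Br\"udern and T. D. Wooley, \emph{On Waring's problem for larger powers}, J. Reine Angew. Math. \textbf{805} (2023), 115--142.

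\bibitem[DH37]{DH}
H. Davenport and H. Heilbronn, \emph{On Waring's problem: two cubes and one square}, Proc. London Math. Soc. (2) \textbf{43} (1937), 73--104.

\bibitem[FGK23]{FGK}
K. Ford, B. Green, and D. Koukoulopoulos, \emph{Equal sums in random sets and the concentration of divisors}, Invent. Math. \textbf{232} (2023), 1027--1160.

\bibitem[FKT23]{FKT}
K. Ford, D. Koukoulopoulos, and T. Tao, \emph{A lower bound on the mean value of the Erd\H{o}s--Hooley Delta function}, arXiv:2308.11987.

\bibitem[Gal67]{Gallagher}
P. X. Gallagher, \emph{The large sieve}, Mathematika \textbf{14} (1967), 14--20.

\bibitem[Gre66]{Greaves}
G. Greaves, \emph{On the representation of a number as a sum of two fourth powers}, Math. Z. \textbf{94} (1966), 223--234.

\bibitem[Hoo79]{Hooley}
C. Hooley, \emph{On a new technique and its applications to the theory of numbers}, Proc. London Math. Soc. (3) \textbf{38} (1979), 115--151.

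\bibitem[IK04]{IK}
H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem[KT23]{KT}
D. Koukoulopoulos and T. Tao, \emph{An upper bound on the mean value of the Erd\H{o}s--Hooley Delta function}, Proc. Lond. Math. Soc. (3) \textbf{127} (2023), 1865--1885.

\bibitem[Lan89]{Landreau}
B. Landreau, \emph{A new proof of a theorem of van der Corput}, Bull. London Math. Soc. \textbf{21} (1989), 366--368.

\bibitem[LZ21]{LZ}
J. Liu and L. Zhao, \emph{Representation by sums of unlike powers}, J. Reine Angew. Math. \textbf{781} (2021), 19--55.

\bibitem[MR16]{MR}
K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. (2) \textbf{183} (2016), 1015--1056.

\bibitem[MT85]{MT}
H. Maier and G. Tenenbaum, \emph{On the normal concentration of divisors}, J. London Math. Soc. (2) \textbf{31} (1985), 393--400.

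\bibitem[NT98]{NT}
M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. \textbf{180} (1998), 119--144.

\bibitem[Rob11]{Robert}
O. Robert, \emph{Sur le nombre des entiers repr\'esentables comme somme de trois puissances}, Acta Arith. \textbf{149} (2011), 1--21.

\bibitem[Rot49]{Roth}
K. F. Roth, \emph{Proof that almost all positive integers are sums of a square, a positive cube and a fourth power}, J. London Math. Soc. \textbf{24} (1949), 4--13.

\bibitem[SW95]{SW}
C. M. Skinner and T. D. Wooley, \emph{Sums of two $k$th powers}, J. Reine Angew. Math. \textbf{462} (1995), 57--68.

\bibitem[Ten86]{Ten86}
G. Tenenbaum, \emph{Fonctions $\Delta$ de Hooley et applications}, S\'eminaire de th\'eorie des nombres, Paris 1984--85, Progr. Math. \textbf{63}, Birkh\"auser, 1986, 225--239.

\bibitem[Vau80]{Vau80}
R. C. Vaughan, \emph{A ternary additive problem}, Proc. London Math. Soc. (3) \textbf{41} (1980), 516--532.

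\bibitem[Vau86]{Vau86}
R. C. Vaughan, \emph{On Waring's problem for cubes}, J. Reine Angew. Math. \textbf{365} (1986), 122--170.

\bibitem[Woo95]{Wooley}
T. D. Wooley, \emph{Breaking classical convexity in Waring's problem: sums of cubes and quasi-diagonal behaviour}, Invent. Math. \textbf{122} (1995), 421--451.

\end{thebibliography}

\end{document}
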